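\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\SL}{\mathrm{SL}(2,\Z)}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\scg}{\mathrm{scg}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\diam}{\mathrm{diam}}

\begin{document}

\title[Small volume without short closed geodesics]{Riemannian manifolds of small volume\\ without short closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53C22, 53C23, 58E10}
\keywords{Shortest closed geodesic, systolic inequalities, collapse}

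\begin{abstract}
In 1983 Gromov asked whether every closed Riemannian $n$-manifold has a closed geodesic of length at most $c_n\,\vol^{1/n}$. We show that the answer is negative in every dimension $n\geq4$, even for metrics with sectional curvature bounded from below. In every dimension $n\geq10$ we also construct simply connected counterexamples. The examples are obtained from the universal family of flat 2-tori over a modular curve, by filling its cusps in such a way that every short loop slides to a point.

\tableofcontents
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Lusternik and Fet \cite{LF}, every closed Riemannian manifold has a closed geodesic. On the 2-sphere there are three simple ones, by Lusternik-Schnirelmann \cite{LS}, and infinitely many in all, by Bangert \cite{Ban}, Franks \cite{Fra} and Hingston \cite{Hin}. De Philippis, Marini, Mazzucchelli and Suhr \cite{DMMS} extended these two results to reversible Finsler metrics, and a recent preprint \cite{OAI} treats the infinitude of closed geodesics on Riemannian spheres of every dimension. The basic quantitative problem behind all these existence theorems is to estimate the length of the first closed geodesic.

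We denote by $\scg(M,g)$ the least length of a non-constant closed geodesic, contractible or not, of a closed Riemannian manifold $(M,g)$. Gromov \cite{Gro} asked whether there is a constant $c_n$, depending only on $n=\dim(M)$, such that
\begin{equation}
\label{e:Gromov}
\scg(M,g)\leq c_n\,\vol(M,g)^{1/n};
\end{equation}
see also the survey \cite{CK}. His systolic inequality \cite{Gro} gives \eqref{e:Gromov} for essential manifolds, such as the aspherical ones and the real projective spaces. Croke \cite{Cro} proved it for $S^2$, which completes the case of surfaces; see \cite{Rot} for a better constant. It also holds for convex hypersurfaces of Euclidean spaces \cite{Tre,Cro}.

On general manifolds, \eqref{e:Gromov} is known if closed geodesics are replaced by more flexible objects: geodesic loops, according to Sabourau \cite{Sab}, or stationary 1-cycles, according to Nabutovsky and Rotman \cite{NR}. Its analogue for general Reeb flows is false, as shown by Abbondandolo, Bramham, Hryniewicz and Salom\~ao \cite{ABHS} and by Sa\u{g}lam \cite{Sag}, but their constructions do not produce geodesic flows. In this paper we show that \eqref{e:Gromov} itself is false.

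\subsection{A counterexample in dimension four}

Our main result is the following.

\begin{thm}
\label{t:main}
There is a closed, connected, orientable 4-manifold $M$ that admits, for every $\epsilon>0$, a smooth Riemannian metric $g$ such that
\begin{align*}
\scg(M,g)\geq1,\qquad \vol(M,g)<\epsilon,\qquad \sec_g\geq-1.
\end{align*}
\end{thm}

A closed geodesic of a Riemannian product projects to a possibly constant closed geodesic of each factor. Therefore, for every $n\geq5$, the same statement holds for the product of $M$ with the unit sphere $S^{n-4}$.

\begin{cor}
\label{c:main}
In every dimension $n\geq4$ there is a closed manifold on which the ratio $\scg^n/\vol$ is unbounded. In particular, no constant $c_n$ satisfies \eqref{e:Gromov}.
\hfill\qed
\end{cor}

\begin{rem}
The lower curvature bound in Theorem~\ref{t:main} cannot be replaced by an upper one. If $\sec_g\leq1$ and $\scg(M,g)\geq1$, Klingenberg's lemma shows that the injectivity radius is at least $1/2$, and this bounds the volume from below \cite{Ber}. The theorem also shows that the short loops of \cite{Sab} and the short stationary 1-cycles of \cite{NR} cannot always be chosen to consist of closed geodesics.
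\hfill\qed
\end{rem}

The idea of the construction is simple. For $z$ in the upper half-plane, rescale the flat torus $\C/(\Z+z\Z)$ to unit area. Its closed geodesics in the class $(k_1,k_2)\in\Z^2\setminus\{0\}$ have length
\[
\frac{|k_1+zk_2|}{\sqrt{\mathrm{Im}\,z}}.
\]
As a function of $z$, this length has no critical points, and it tends to zero at a rational point of the circle at infinity. Hence, if we assemble these tori into a bundle over a modular curve and make them very small, every short loop in a fiber can be shortened by sliding it toward a cusp. In each cusp we let the shortest circle of the fiber shrink to a point, after the complementary circle has grown to a definite size. This produces a closed manifold, and the short loops now slide all the way to constant curves.

The torus bundle is classical: it is the smooth part of an elliptic modular surface \cite{Shi}, and its natural metric is modeled on the geometry $F^4$, see \cite{Wal}. Shrinking the orbits of local torus actions goes back to Cheeger \cite{Che} and Cheeger-Gromov \cite{CG}, and was used by Paternain and Petean \cite{PP} to collapse with a lower curvature bound. The point of the present paper is that this particular collapse can be performed without creating any short closed geodesic.

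\subsection{Simply connected counterexamples}

The manifold of Theorem~\ref{t:main} has a free fundamental group of rank three, which acts on the homology of the tori by monodromy. Nevertheless, the failure of \eqref{e:Gromov} is not tied to the fundamental group.

\begin{thm}
\label{t:group}
Let $G$ be a finitely presented group, for instance the trivial one, and let $n\geq10$. There are a closed connected $n$-manifold $X$ with $\pi_1(X)\cong G$ and a constant $D>0$ such that, for every $\epsilon>0$, some smooth Riemannian metric $g$ on $X$ satisfies
\begin{align*}
\scg(X,g)\geq1,\qquad \vol(X,g)<\epsilon,\qquad \diam(X,g)\leq D.
\end{align*}
\end{thm}

The proof uses two copies of $M$, and keeps at least one of them collapsed while the fundamental group of the other is being killed. This way of passing from one collapse to another is borrowed from Cheeger-Gromov's treatment of graph manifolds \cite{CG}.

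Our examples do not decide whether \eqref{e:Gromov} holds in dimension three, or on the spheres $S^n$ with $n\geq3$. Nor do they decide the analogous question with the diameter in place of $\vol^{1/n}$.

\subsection{Organization of the paper}
Section~\ref{s:manifold} introduces the manifold $M$ and a class of metrics on it. In Section~\ref{s:geodesics} we bound from below the length of their closed geodesics, uniformly over the class. Theorem~\ref{t:main} is proved in Section~\ref{s:curvature}, and Theorem~\ref{t:group} in Section~\ref{s:group}.

\section{The four-manifold and its metrics}
\label{s:manifold}

\subsection{The universal family of flat tori}

Let $\HH=\{z=x+iy\ |\ y>0\}$ be the upper half-plane. We will use the coordinates $x$ and $r:=\log y$, in which the hyperbolic metric is $\diff r^2+e^{-2r}\diff x^2$. Let $\T^2=\R^2/\Z^2$, with coordinates $\theta=(\theta_1,\theta_2)$. A matrix $S=(m_{ij})\in\SL$ acts on $\HH\times\T^2$ by $S(z,\theta)=(z',\theta')$, where
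\begin{align*}
z'=\frac{m_{11}z+m_{12}}{m_{21}z+m_{22}},\qquad
\theta_1'=m_{11}\theta_1-m_{12}\theta_2,\qquad
\theta_2'=-m_{21}\theta_1+m_{22}\theta_2.
\end{align*}
This action preserves the orientation, and satisfies
\begin{align}
\label{e:transformation}
\diff\theta_1'+z'\diff\theta_2'=\frac{\diff\theta_1+z\,\diff\theta_2}{m_{21}z+m_{22}},
\qquad
y'=\frac{y}{|m_{21}z+m_{22}|^2}.
\end{align}
We set
\[\sigma:=\diff\theta_1+x\,\diff\theta_2.\]
By \eqref{e:transformation}, the tensor $y^{-1}|\diff\theta_1+z\,\diff\theta_2|^2=e^{-r}\sigma^2+e^r\diff\theta_2^2$ is invariant. Hence, for every $\lambda>0$, the group $\SL$ acts by isometries of
\begin{align}
\label{e:model}
\diff r^2+e^{-2r}\diff x^2+\lambda^{-1}\big(e^{-r}\sigma^2+e^{r}\diff\theta_2^2\big).
\end{align}

Let $P\subset\SL$ be the subgroup defined by $m_{21}=0$. It is generated by the two maps
\begin{equation}
\label{e:P}
\begin{split}
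(x,r,\theta_1,\theta_2)&\mapsto(x+1,r,\theta_1-\theta_2,\theta_2),\\
(x,r,\theta_1,\theta_2)&\mapsto(x,r,-\theta_1,-\theta_2),
\end{split}
\end{equation}
and so it preserves $r$, $\diff x$, $\sigma^2$, and $\diff\theta_2^2$. For $S\notin P$, the second equation in \eqref{e:transformation} gives
\begin{align}
\label{e:heights}
y\,y'\leq m_{21}^{-2}\leq1.
\end{align}
In particular, any two images of the horoball $\{r>1\}$ under $\SL$ are equal or disjoint, and all of them but $\{r>1\}$ itself lie in $\{r<-1\}$. We also recall that every orbit of $\SL$ in $\HH$ contains a point with $y\geq\sqrt3/2$, and hence with $r>-1/4$.

Finally, let $\Gamma\subset\SL$ be the normal subgroup of matrices that are congruent to the identity modulo 3. It acts freely and properly discontinuously on $\HH$. The quotient $\HH/\Gamma$ is a sphere with four cusps and hyperbolic area $4\pi$. The group $\Gamma\cap P$ is generated by the third power of the first map in \eqref{e:P}.

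\subsection{Filling the cusps}

Given $R\geq3$, we remove from $\HH$ the horoball $\{r>R\}$ and all its images under $\SL$. What remains is a surface $\HH_R$ bounded by horocycles. In $\HH_R\times\T^2$, we collapse to a point each circle
\[\{z\}\times(\R/\Z)\times\{\theta_2\}\quad\mbox{with }r(z)=R,\]
as well as each image of such a circle under $\SL$. This is consistent, since $P$ permutes the displayed circles. We denote the resulting space by $N_R$. It carries an action of $\SL$ and an equivariant projection onto $\HH_R$.

Let $\UU\subset N_R$ be the open set lying over the strip $\{-1<r\leq R\}$. By means of the complex coordinate
\[\zeta:=(R-r)\,e^{2\pi i\theta_1},\]
we identify
\begin{align*}
\UU=\big\{(x,\theta_2,\zeta)\in\R\times(\R/\Z)\times\C\ \big|\ |\zeta|<R+1\big\}.
\end{align*}
The maps \eqref{e:P} become
\[
(x,\theta_2,\zeta)\mapsto(x+1,\theta_2,e^{-2\pi i\theta_2}\zeta),
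\qquad
(x,\theta_2,\zeta)\mapsto(x,-\theta_2,\bar\zeta),
\]
and are smooth across $\{\zeta=0\}$. The images of $\UU$ under $\SL$ cover $N_R$, and by \eqref{e:heights} those with $S\notin P$ do not meet $\{\zeta=0\}$. They therefore define a smooth structure on $N_R$, for which the action is smooth. Since $\Gamma$ acts freely, properly discontinuously, and cocompactly on $\HH_R$, the quotient
\[M:=N_R/\Gamma\]
is a closed connected 4-manifold. It is orientable, because so is the complement of the collapsed locus, which has codimension two.

The diffeomorphism type of $M$ does not depend on $R$. Indeed, it suffices to change the coordinate $r$ in the cusps by a diffeomorphism $[1,R]\to[1,R']$ that is the identity near $1$ and a translation near $R$.

\begin{rem}
The manifold $M$ is the union of a $\T^2$-bundle over a four-holed sphere and of four disk bundles over 2-tori. The fundamental group of the $\T^2$-bundle is $\Z^2\rtimes\Gamma$, and the disk bundles kill the primitive vectors of $\Z^2$. Thus $\pi_1(M)\cong\Gamma$ is free of rank three.
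\hfill\qed
\end{rem}

\subsection{Riemannian metrics}

We fix a smooth function $c:[-1,\infty)\to[e^{-2},e]$ such that
\begin{align*}
c(r)=e^{-r}\mbox{ on }[-1,1],\qquad -1\leq c'<0\mbox{ on }[1,2),\qquad c\equiv e^{-2}\mbox{ on }[2,\infty).
\end{align*}
A \textbf{profile} of depth $R\geq3$ is a pair of smooth functions $A:[-1,R)\to(0,\infty)$ and $B:[-1,R]\to(0,\infty)$ with the following properties.
\begin{itemize}
\item[(P1)] For some $\lambda>0$, we have $A=\lambda e^{r}$ and $B=\lambda e^{-r}$ on $[-1,1]$.
\item[(P2)] We have $A'>0$ and $-8A'\leq B'\leq0$ on $[-1,R)$.
\item[(P3)] We have $B'<0$ on $[-1,R-1)$, and on $[R-1,R]$ the function $B$ is equal to a constant that is at most $1$.
\item[(P4)] For some $\kappa\geq0$, we have $A=(2\pi(R-r))^{-2}+\kappa$ near $R$.
\end{itemize}
Notice that (P1) is compatible with (P2), since $e^2<8$. To a profile we associate the metric
\begin{align}
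\label{e:metric}
g=\diff r^2+c(r)^2\,\diff x^2+A(r)^{-1}\sigma^2+B(r)^{-1}\diff\theta_2^2
\end{align}
on $\UU\setminus\{\zeta=0\}$. The squared norm of a covector $p=p_r\diff r+p_x\diff x+p_1\diff\theta_1+p_2\diff\theta_2$ is
\begin{align}
\label{e:cometric}
|p|^2=p_r^2+c^{-2}p_x^2+A\,p_1^2+B\,(p_2-xp_1)^2.
\end{align}

\begin{lem}
\label{l:metric}
The tensor \eqref{e:metric} extends to a smooth $\SL$-invariant Riemannian metric on $N_R$. The induced metric on $M$, still denoted by $g$, satisfies
\begin{align}
\label{e:volume}
\vol(M,g)\leq\frac{4\pi}{\lambda}+12\int_1^R\frac{\diff r}{\sqrt{A(r)B(r)}}.
\end{align}
\end{lem}

\begin{proof}
We write $\zeta=\xi_1+i\xi_2$, and denote by $\eta_1,\eta_2$ the momenta conjugate to $\xi_1,\xi_2$. Then
\begin{align*}
p_1=2\pi(\xi_1\eta_2-\xi_2\eta_1),\qquad
\eta_1^2+\eta_2^2=p_r^2+\frac{p_1^2}{(2\pi(R-r))^2}.
\end{align*}
By (P4), near $\{\zeta=0\}$ the expression \eqref{e:cometric} equals
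\begin{align}
\label{e:cometric_core}
\eta_1^2+\eta_2^2+\kappa\,p_1^2+c^{-2}p_x^2+B\,(p_2-xp_1)^2,
\end{align}
where $c$ and $B$ are constant. This quadratic form is smooth and positive definite also at $\zeta=0$. Thus $g$ is a smooth $P$-invariant metric on $\UU$, and by (P1) it agrees with \eqref{e:model} on $\{-1<r\leq1\}$.

We define $g$ over the images of $\{r>1\}$ by invariance, and over their complement by \eqref{e:model}. Since the other images of $\{r>1\}$ lie in $\{r<-1\}$, this is an extension of the metric on $\UU$.

Over the complement of the horoballs, the tori have area $1/\lambda$, and the base has area at most $4\pi$ modulo $\Gamma$. Each of the four cusps has width 3, and volume $3\int_1^Rc\,(AB)^{-1/2}\diff r$. Since $c\leq1$ on $[1,R]$, we obtain \eqref{e:volume}.
\end{proof}

\section{Absence of short closed geodesics}
\label{s:geodesics}

The next statement is the heart of the paper. It allows the profile to depend on an additional coordinate, which will be needed in Section~\ref{s:group}.

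\begin{prop}
\label{p:no_short}
Let $I\subset\R$ be an open interval, and $g_s$, $s\in I$, a smooth family of metrics on $M$ associated with profiles $(A_s,B_s)$ of the same depth $R$. Then every non-constant closed geodesic of
\[(M\times I,\ g_s+\diff s^2)\]
has length at least $1/25$. In particular, $\scg(M,g)\geq1/25$ for the metric $g$ associated with any profile.
\end{prop}

The last assertion follows by considering a constant family. For the rest of this section we fix a 1-periodic geodesic $t\mapsto(\gamma(t),s(t))$ of $M\times I$ of length less than $1/25$. We must show that it is constant.

\subsection{Localization}

The first step consists in lifting $\gamma$ to the chart $\UU$.

\begin{lem}
\label{l:localization}
Up to applying an element of $\SL$, the curve $\gamma$ lifts to a 1-periodic curve in $\UU$. Along this lift, $r$ varies by less than $1/25$, and $x$ varies by less than $1/3$.
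\end{lem}

\begin{proof}
Let $\tilde\gamma:\R\to N_R$ be a lift, so that $\tilde\gamma(t+1)=S\tilde\gamma(t)$ for some $S=(m_{ij})\in\Gamma$. The group $\SL$ normalizes $\Gamma$ and preserves every $g_s$. We can therefore assume that $\tilde\gamma(0)$ is a point of $\UU$ with $r>-1/4$.

On $\UU$ we have $g_s\geq\diff r^2+e^{-4}\diff x^2$. Hence $\tilde\gamma|_{[0,1]}$ stays in the portion of $\UU$ where $r>-1/2$. Along this path, $r$ varies by less than $1/25$, and $x$ by less than $e^2/25<1/3$.

The product of the values of $y$ at $\tilde\gamma(0)$ and $\tilde\gamma(1)$ is larger than $1/e>1/9$. Since $m_{21}$ is a multiple of 3, inequality \eqref{e:heights} forces $m_{21}=0$. Thus $S\in\Gamma\cap P$, and $S$ translates $x$ by a multiple of 3. As $x$ varies by less than $1/3$, we conclude that $S$ is the identity.
\end{proof}

\subsection{The equations of motion}

From now on we see $\gamma$ as a closed curve in $\UU$. The geodesic flow of $\UU\times I$ has Hamiltonian $\tfrac12(p_s^2+|p|^2)$, where $|p|^2$ is given by \eqref{e:cometric} with $A=A_s$ and $B=B_s$. The rotations of $\zeta$ and the translations of $\theta_2$ are isometries, and so $p_1$ and $p_2$ are constant along our geodesic. All the other momenta are 1-periodic.

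We denote by a prime the derivative with respect to $r$. Hamilton's equations include
\begin{align}
\label{e:Ham_x}
\dot x=c^{-2}p_x,\qquad
\dot p_x=B\,p_1(p_2-xp_1),\qquad
\dot\theta_2=B\,(p_2-xp_1).
\end{align}
By \eqref{e:cometric_core}, these equations also hold at $\zeta=0$. Where $\zeta\neq0$, we further have
\begin{align}
\label{e:Ham_theta}
\dot\theta_1&=A\,p_1-x\,\dot\theta_2,\\
\label{e:Ham_r}
\ddot r&=c^{-3}c'\,p_x^2-\tfrac12A'p_1^2-\tfrac12B'(p_2-xp_1)^2.
\end{align}

\begin{proof}[Proof of Proposition~\ref{p:no_short}]
We distinguish three cases.

\vspace{5pt}

\emph{Case 1: $p_1\neq0$.} The vector field $\partial_{\theta_1}$ vanishes on $\{\zeta=0\}$, so $\gamma$ avoids this set. Since $p_x$ is periodic, $\dot p_x$ vanishes at some time, and by \eqref{e:Ham_x} so does $p_2-xp_1$. As $x$ varies by less than $1/3$, at all times we have
\[(p_2-xp_1)^2\leq\tfrac19\,p_1^2.\]
We insert this bound in \eqref{e:Ham_r}. Using $c'\leq0$ and (P2), we obtain
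\begin{align*}
\ddot r\leq-\tfrac12\,p_1^2\big(A'+\tfrac19B'\big)\leq-\tfrac1{18}\,p_1^2\,A'<0.
\end{align*}
This contradicts the periodicity of $r$.

\vspace{5pt}

In the remaining cases $p_1=0$. By \eqref{e:Ham_x}, $p_x$ is then constant. Since $x$ is periodic and $\dot x=c^{-2}p_x$, we must have $p_x=0$.

\vspace{5pt}

\emph{Case 2: $p_1=0$ and $p_2\neq0$.} The derivative $\dot\theta_2=Bp_2$ never vanishes, so $\theta_2$ winds at least once around $\R/\Z$. If $r\geq R-1$ along the whole curve, (P3) shows that the length of our geodesic is at least
\[\int_0^1B^{-1/2}|\dot\theta_2|\,\diff t\geq1,\]
contrary to our assumption. Therefore $r(t_0)<R-1$ for some $t_0$, and by Lemma~\ref{l:localization} the curve avoids $\{\zeta=0\}$. Equation \eqref{e:Ham_r} now reads
\[\ddot r=-\tfrac12B'p_2^2\geq0,\]
and by (P3) the inequality is strict at $t_0$. This again contradicts the periodicity of $r$.

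\vspace{5pt}

\emph{Case 3: $p_1=p_2=0$.} By \eqref{e:Ham_x}, $x$ and $\theta_2$ are constant. Consider the smooth periodic function $u:=|\zeta|^2=(R-r)^2$. Where $u>0$, equation \eqref{e:Ham_r} gives $\ddot r=0$, and so $\ddot u=2\dot r^2\geq0$. The zeros of $u$ are minima, so $\ddot u\geq0$ there as well. Thus $u$ is convex, and hence constant. If $u\equiv0$, then $\zeta\equiv0$. If $u>0$, then $r$ is constant, and so is $\theta_1$ by \eqref{e:Ham_theta}. In both cases $\gamma$ is constant.

\vspace{5pt}

Only the third case can occur. Since $\gamma$ is constant, the covector $p$ vanishes identically, and $\ddot s=-\tfrac12\partial_s|p|^2=0$. Being periodic, $s$ is constant too.
\end{proof}

\section{Collapse with curvature bounded from below}
\label{s:curvature}

In view of Proposition~\ref{p:no_short}, in order to prove Theorem~\ref{t:main} it remains to find profiles whose metrics have small volume and a uniform lower curvature bound. We will take $\lambda=e^R$, and let the depth $R$ go to infinity.

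\subsection{Choice of the profiles}

We begin with the length $a=A^{-1/2}$ of the circle that is collapsed in the cusp.

\begin{lem}
\label{l:a}
For every $R\geq3$ there is a smooth function $a:[-1,R]\to[0,\infty)$ such that $a=e^{-(R+r)/2}$ on $[-1,R-1]$, $a=2\pi(R-r)$ near $R$, and
\[-2\pi\leq a'<0,\qquad a''\leq a.\]
\end{lem}

\begin{proof}
We set $a_0:=e^{-(R+r)/2}$, $a_1:=2\pi(R-r)$, and $\delta:=e^{-R}/2$. Let $\phi:\R\to\R$ be a smooth convex function such that $\phi(v)=0$ for $v\leq-\delta$ and $\phi(v)=v$ for $v\geq\delta$. Notice that $0\leq\phi'\leq1$. We define
\[a:=a_0-\phi(a_0-a_1).\]
We have $a_0-a_1<-\delta$ on $[-1,R-1]$, and $a_0-a_1>\delta$ near $R$. Hence $a$ has the required form on these sets. Moreover,
\begin{align*}
a'=(1-\phi')\,a_0'+\phi'a_1'\in[-2\pi,0),
\qquad
a''\leq\tfrac14(1-\phi')\,a_0.
\end{align*}
In particular $a>0$ on $[-1,R)$, and $a''\leq0$ wherever $\phi'=1$. Wherever $\phi'<1$ we have $a_0-a_1<\delta$. There $a\geq a_0-\delta\geq a_0/2$, and so $a''\leq a$.
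\end{proof}

Next, we fix a smooth function $B_*:(-\infty,0]\to[1,\infty)$, independent of $R$, such that
\begin{align*}
B_*(v)=e^{-v}\mbox{ for }v\leq-2,\qquad B_*'<0\mbox{ on }[-2,-1),\qquad B_*\equiv1\mbox{ on }[-1,0].
\end{align*}
We set
\begin{align}
\label{e:long_profile}
A(r):=a(r)^{-2},\qquad B(r):=B_*(r-R).
\end{align}

\begin{lem}
\label{l:long_profile}
For all $R$ large enough, \eqref{e:long_profile} is a profile. The associated metrics $g_R$ satisfy $\vol(M,g_R)\to0$ as $R\to\infty$.
\end{lem}

\begin{proof}
On $[-1,R-2]$ we have $A=e^{R+r}$ and $B=e^{R-r}$. This gives (P1) with $\lambda=e^R$, as well as (P2) on this interval. On $[R-2,R-1]$ we have $A'\geq e^{2R-2}$, whereas $B'$ is non-positive and bounded independently of $R$. So (P2) holds there for large $R$. On $[R-1,R)$ we have $A'>0=B'$. Properties (P3) and (P4) are immediate.

The function $(AB)^{-1/2}$ equals $e^{-R}$ on $[1,R-2]$, and is at most $e^{1-R}$ on $[R-2,R)$. By \eqref{e:volume},
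\[
\vol(M,g_R)\leq(4\pi+12R+24e)\,e^{-R}.
\qedhere
\]
\end{proof}

\subsection{Curvature bounds}

\begin{lem}
\label{l:curvature}
There is $C>0$ such that $\sec_{g_R}\geq-C$ for all $R$ large enough.
\end{lem}

\begin{proof}
By invariance and continuity, it is enough to work in $\UU\setminus\{\zeta=0\}$. We set $b:=B^{-1/2}$, and consider the orthonormal coframe
\[
\omega^0=\diff r,\qquad \omega^1=a\,\sigma,\qquad \omega^2=c\,\diff x,\qquad \omega^3=b\,\diff\theta_2.
\]
We write $\omega^{ij}:=\omega^i\wedge\omega^j$ and $k:=a/(2bc)$. Since $\diff\sigma=\diff x\wedge\diff\theta_2$, we have $\diff\omega^0=0$ and
\begin{align*}
\diff\omega^1=\frac{a'}{a}\,\omega^{01}+2k\,\omega^{23},\qquad
\diff\omega^2=\frac{c'}{c}\,\omega^{02},\qquad
\diff\omega^3=\frac{b'}{b}\,\omega^{03}.
\end{align*}

On $[-1,R-1]$, the four functions $a'/a$, $b'/b$, $c'/c$, $k$ and their first derivatives are bounded independently of $R$. Indeed, on $[-1,R-2]$ we have $a'/a=-1/2$, $b'/b=1/2$, and $a/b=e^{-r}$. On $[R-2,R-1]$ we still have $a'/a=-1/2$ and $a\leq1$, while $b$ is a translate of a fixed positive function. By Cartan's structure equations, the curvature tensor is uniformly bounded over $[-1,R-1]$.

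On $[R-1,R)$ we have $b=1$, $c=e^{-2}$, and $k=e^2a/2$. The non-zero connection forms are, up to antisymmetry,
\begin{align*}
\omega^1_0=\frac{a'}{a}\,\omega^1,\qquad
\omega^1_2=k\,\omega^3,\qquad
\omega^1_3=-k\,\omega^2,\qquad
\omega^2_3=-k\,\omega^1.
\end{align*}
Using $k\,a'/a=k'$, we find the curvature forms
\begin{align*}
\Omega^1_0&=\frac{a''}{a}\,\omega^{01}+2k'\omega^{23}, &
\Omega^2_0&=k'\omega^{13}, &
\Omega^3_0&=-k'\omega^{12},\\
\Omega^2_3&=-2k'\omega^{01}-3k^2\omega^{23}, &
\Omega^1_2&=k'\omega^{03}+k^2\omega^{12}, &
\Omega^1_3&=-k'\omega^{02}+k^2\omega^{13}.
\end{align*}
By Lemma~\ref{l:a}, both $k$ and $k'$ are uniformly bounded. Hence the sectional curvature of the plane spanned by two orthonormal vectors $v,w$ differs from
\[-\frac{a''}{a}\,\omega^{01}(v,w)^2\]
by a uniformly bounded amount. Since $a''\leq a$, the latter quantity is at least $-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
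Let $C$ be given by Lemma~\ref{l:curvature}, and set $\Lambda:=\max\{C,25^2\}$. For all $R$ large enough, the metric $\Lambda g_R$ has sectional curvature at least $-1$. By Proposition~\ref{p:no_short}, it satisfies $\scg(M,\Lambda g_R)\geq1$. Its volume is $\Lambda^2\vol(M,g_R)$, which tends to zero as $R\to\infty$ by Lemma~\ref{l:long_profile}.
\end{proof}

\section{Prescribing the fundamental group}
\label{s:group}

\subsection{A monotone family of metrics}

We now keep the depth $R=3$ fixed, and collapse $M$ by a deformation that is linear in the dual metric, in the manner of Cheeger \cite{Che}.

\begin{lem}
\label{l:monotone}
There is a smooth family of metrics $h_\tau$ on $M$, $\tau\in[0,\infty)$, associated with profiles of depth 3, such that $h_\tau\leq h_0$ for all $\tau$, and $\vol(M,h_\tau)\to0$ as $\tau\to\infty$.
\end{lem}

\begin{proof}
We choose smooth functions $A_0$ on $[-1,3)$ and $\alpha,\beta$ on $[-1,3]$ as follows:
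\begin{itemize}
\item $A_0=e^r$ on $[-1,2]$, $A_0'>0$, and $A_0=(2\pi(3-r))^{-2}$ near $3$;
\item $\alpha=e^r$ on $[-1,2]$, $\alpha'\geq0$, and $\alpha$ is constant near $3$;
\item $\beta=e^{-r}$ on $[-1,1]$, $-1\leq\beta'\leq0$ on $[1,2]$, and $\beta\equiv0$ on $[2,3]$.
\end{itemize}
We set
\[A_\tau:=A_0+\tau\alpha,\qquad B_\tau:=c+\tau\beta.\]
Property (P1) holds with $\lambda=1+\tau$, and (P4) holds with $\kappa=\tau\alpha(3)$. On $[-1,2)$ we have $B_\tau'\leq c'<0$, and on $[2,3]$ we have $B_\tau\equiv e^{-2}$. This gives (P3). On $[1,2]$ we have $B_\tau'\geq-(1+\tau)\geq-A_\tau'$, and (P2) is clear on the rest of $[-1,3)$. Thus $(A_\tau,B_\tau)$ is a profile, and we let $h_\tau$ be the associated metric.

By \eqref{e:cometric}, the dual metrics have the form $h_\tau^*=h_0^*+\tau Q$, where $Q=h_1^*-h_0^*$ is smooth and positive semi-definite. Therefore $h_\tau$ depends smoothly on $\tau$, and $h_\tau\leq h_0$. Finally, $A_\tau B_\tau\geq\tau/e$ on $[1,3)$, and \eqref{e:volume} gives $\vol(M,h_\tau)=O(\tau^{-1/2})$.
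\end{proof}

\subsection{Gluing two collapses}

Let $G$ and $n\geq10$ be as in Theorem~\ref{t:group}, and set $m:=n-9\geq1$. The manifold $M\times D^{m+1}$ is orientable and has dimension $n-4\geq6$. By surgery on finitely many disjoint circles in its interior, we turn it into a simply connected manifold $V_2$. We let $V_1$ be the interior connected sum of $V_2$ with a closed $(n-4)$-manifold whose fundamental group is $G$. Thus
\begin{align*}
\partial V_1=\partial V_2=M\times S^m,\qquad \pi_1(V_1)\cong G,\qquad \pi_1(V_2)=1,
\end{align*}
and both homomorphisms $\pi_1(\partial V_i)\to\pi_1(V_i)$ are trivial.

We attach a collar to $V_i$ along $\partial V_i=M\times S^m\times\{-3\}$, and obtain the open manifold
\[W_i:=V_i\cup\big(M\times S^m\times[-3,1)\big).\]
We denote by $s$ the last coordinate of the collar. The manifold $X$ is obtained by gluing $X_1:=M\times W_1$ to $X_2:=M\times W_2$ through the identification
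\begin{align}
\label{e:gluing}
\big(q,(q',v,s)\big)\sim\big(q',(q,v,-s)\big),\qquad q,q'\in M,\ v\in S^m,\ s\in(-1,1),
\end{align}
which exchanges the two copies of $M$. It is a closed connected $n$-manifold.

\begin{lem}
\label{l:pi1}
The fundamental group of $X$ is isomorphic to $G$.
\end{lem}

\begin{proof}
The intersection $X_1\cap X_2=M\times M\times S^m\times(-1,1)$ is connected. Its fundamental group $\pi_1(M)\times\pi_1(M)\times\pi_1(S^m)$ maps to $\pi_1(X_1)=\pi_1(M)\times G$ through the projection onto the first factor, and to $\pi_1(X_2)=\pi_1(M)$ through the projection onto the second one. By van Kampen's theorem, $\pi_1(X)$ is the free product of $\pi_1(M)\times G$ and $\pi_1(M)$, modulo the relations that kill both copies of $\pi_1(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:group}]
Let $\psi:\R\to[0,1]$ be a smooth function such that $\psi(s)=0$ for $s\leq-2$ and $\psi(s)=1$ for $s\geq-1$. We denote by $g_{S^m}$ the unit round metric. On the collar of $W_i$ we consider the metric
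\[
w_{i,\tau}:=h_{\tau\psi(s)}+g_{S^m}+\diff s^2.
\]
It does not depend on $\tau$ for $s\leq-2$, and we extend it smoothly over $V_i$, independently of $\tau$. We equip $X_i=M\times W_i$ with the product metric $h_\tau+w_{i,\tau}$. On $X_1\cap X_2$, both metrics are equal to $h_\tau+h_\tau+g_{S^m}+\diff s^2$, and the identification \eqref{e:gluing} is an isometry. We thus obtain a smooth metric $\hat g_\tau$ on $X$.

By Lemma~\ref{l:monotone} we have $w_{i,\tau}\leq w_{i,0}$ and $\hat g_\tau\leq\hat g_0$. Therefore $\diam(X,\hat g_\tau)\leq\diam(X,\hat g_0)$, and
\begin{align*}
\vol(X,\hat g_\tau)\leq\vol(M,h_\tau)\big(\vol(W_1,w_{1,0})+\vol(W_2,w_{2,0})\big)\longrightarrow0
\quad\mbox{as }\tau\to\infty.
\end{align*}

It remains to bound $\scg(X,\hat g_\tau)$ from below. The open set $V_i\cup\{s<-2\}$ is relatively compact in $W_i$, and its metric does not depend on $\tau$. Hence there is $\ell\in(0,1/25]$, independent of $i$ and $\tau$, such that this set contains no non-constant closed geodesic shorter than $\ell$.

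Consider a closed geodesic of $(X,\hat g_\tau)$ of length less than $\ell$. The sets $X\setminus X_1$ and $X\setminus X_2$ are at distance at least 2, so the geodesic is contained in one of the Riemannian products $X_i=M\times W_i$. Its projection to $M$ is constant by Proposition~\ref{p:no_short}. Its projection to $W_i$ is a closed geodesic shorter than $\ell$, and so it is contained in $V_i\cup\{s<-2\}$ or in $\{-3<s<1\}$. In the first case it is constant by the choice of $\ell$. In the second case it lies in the Riemannian product of $S^m$ with
\[\big(M\times(-3,1),\ h_{\tau\psi(s)}+\diff s^2\big),\]
and it is constant by Proposition~\ref{p:no_short} again.

We have proved that $\scg(X,\hat g_\tau)\geq\ell$ for all $\tau\geq0$. Together with Lemma~\ref{l:pi1}, this shows that the metrics $\ell^{-2}\hat g_\tau$, for $\tau$ large, satisfy the assertions of the theorem with $D=\ell^{-1}\diam(X,\hat g_0)$.
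\end{proof}

\end{document}
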